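# The elastic flow as a sharp interface limit for chiral magnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the motion of thin domain walls in a planar chiral ferromagnet whose Dzyaloshinskii–Moriya constant is close to the value at which the wall tension vanishes. For every Gilbert damping, the solution of the Landau–Lifshitz–Gilbert equation issued from a standard wall stays smooth, and its wall converges to the elastic flow of curves, as long as that flow is smooth and embedded. We also show that the micromagnetic energy Γ-converges at smooth sets to Euler's elastica energy. The main step is a spectrum inequality for a second order system whose slow modes obey a fourth order equation.

## 1. Introduction

This paper concerns the limit $\varepsilon\to0$ of the Landau–Lifshitz–Gilbert equation
$$\varepsilon^4(\partial_tm+\gamma\, m\times\partial_tm)+\mathcal G(m)=0\quad\text{in }\mathbb R^2\times(0,T),\tag{1.1}$$
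where
$$\mathcal G(m)=P_m\mathcal H(m),\qquad \mathcal H(m)=-\varepsilon^2\Delta m-m_3e_3+\varepsilon\kappa(\nabla m_3-e_3\operatorname{div}m_\perp)-\varepsilon^3he_3 .$$
The magnetization $m=(m_\perp,m_3)$ takes values in $\mathbb S^2$ and tends to $-e_3$ at infinity, and $P_m$ is the projection onto $m^\perp$. The parameter $\varepsilon$ is the wall width, $h$ is an applied field, and $\gamma$ is the reciprocal of the damping constant. The equation dissipates the energy
$$E_\varepsilon(m)=\frac1{\varepsilon^3}\int_{\mathbb R^2}\Big(\frac{\varepsilon^2}2|\nabla m|^2+\frac12(1-m_3^2)+\varepsilon\kappa\, m_\perp\cdot\nabla m_3-\varepsilon^3h(1+m_3)\Big)dx,$$
and is its gradient flow when $\gamma=0$. The term with $\kappa$ is the interfacial Dzyaloshinskii–Moriya interaction. The bulk interaction reduces to it by a quarter turn of $m_\perp$.

A straight wall has tension $\varepsilon^{-2}(2-\pi\kappa/2)$. This vanishes at $\kappa_0=4/\pi$, the threshold between the uniform and helical phases [3]. We work in the critical window
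$$\kappa=\kappa_0(1-\lambda\varepsilon^2),\qquad \lambda\in\mathbb R .\tag{1.2}$$
We shall show that a wall $\Gamma=\partial\Omega$ then moves by
$$V=\beta\big(k_{ss}+\tfrac12k^3\big)-\lambda k+h .\tag{1.3}$$
Here $V$ is the outward normal velocity, $k$ is the curvature (positive for a disc), $s$ is arclength, and $\beta$ is an explicit constant. Up to a factor in time, (1.3) is the $L^2$ gradient flow of
$$E_0(\Omega)=\beta\int_\Gamma k^2\,ds+2\lambda|\Gamma|-2h|\Omega| .$$
For $h=0$ it is the elastic flow studied in [9].

For fixed $\kappa$ in a subcritical range, Muratov and Slastikov [17] obtained a perimeter functional as the Γ-limit. Near $\kappa_0$, Rohart and Thiaville [20] estimated the radius of a circular skyrmion from a trial profile. Komineas, Melcher and Venakides [11] derived a full asymptotic series for it. Non-circular walls have been described by inserting an ansatz into the energy or the equation [12, 18]. There are rigorous results on the existence and symmetry of skyrmions [8, 14, 15], and on the stability of one-dimensional walls [6].

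Diffuse approximations of elastica and Willmore energies are usually built from the squared Allen–Cahn operator. For these, see Röger and Schätzle [19] for the Γ-limit and Fei and Liu [10] for the flow. The energy $E_\varepsilon$, in contrast, contains only first derivatives.

### 1.1. Statement of Main Results

As far as we know, neither the law of motion nor the energy of a general curved wall has been derived rigorously in the regime (1.2). We do both. Put
$$\theta(z)=2\arctan e^z,\qquad w=\theta'=\sin\theta=\operatorname{sech}z,$$
$$G(z)=\int_{-\infty}^z(w^2-\kappa_0w^3),\qquad \beta=1-\frac12\int_{\mathbb R}\frac{G^2}{w^2}\,dz .$$
Lemma 2.2 gives $3/4\le\beta<1$. Numerically, $\beta\approx0.96$.

Let $\Gamma$ bound a smooth bounded open set, and let $d$ be its signed distance, positive outside. Fix $\delta>0$ so that the $4\delta$-neighborhoods of the curves considered are tubular. Fix a cutoff $\zeta\in C_c^\infty((-2\delta,2\delta);[0,1])$ equal to $1$ on $[-\delta,\delta]$. The *standard wall* along $\Gamma$ is
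$$m_\varepsilon^\Gamma=(\sin\Theta\,\nabla d,\cos\Theta),\qquad \Theta=\zeta(d)\theta(d/\varepsilon)+(1-\zeta(d))\pi\mathbf 1_{d>0}.$$
We write $\|v\|_{H^3_\varepsilon}=\|v(\varepsilon\,\cdot)\|_{H^3(\mathbb R^2)}$.

**Theorem 1.1.** *Let $\lambda,h,\gamma\in\mathbb R$. Let $\Gamma(t)=\partial\Omega(t)$, $0\le t\le T$, be a smooth embedded solution of (1.3), with $\Omega(t)$ bounded. There are $\varepsilon_0,C>0$ and curves $\Gamma_\varepsilon(t)$, which are normal graphs over $\Gamma(t)$ of height $O(\varepsilon)$ in every $C^r$ norm, with the following property.*

*Suppose that $\varepsilon<\varepsilon_0$, that $m_0$ is $\mathbb S^2$-valued with $m_0+e_3\in\bigcap_rH^r$, and that*
$$\|m_0-m_\varepsilon^{\Gamma(0)}\|_{H^3_\varepsilon}\le\varepsilon^5 .\tag{1.4}$$
*Then the solution of (1.1)–(1.2) with datum $m_0$ is smooth on $[0,T]$, and*
$$|m-m_\varepsilon^{\Gamma_\varepsilon(t)}|+\varepsilon|\nabla(m-m_\varepsilon^{\Gamma_\varepsilon(t)})|\le C\varepsilon\quad\text{on }\mathbb R^2\times[0,T].\tag{1.5}$$
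*In particular, $\{m_3(\cdot,t)=0\}$ is a normal graph over $\Gamma(t)$ of height $O(\varepsilon)$ in $C^1$.*

No correctors appear in (1.4), so the standard wall itself is admissible. The static counterpart is the following.

**Theorem 1.2.** *Assume (1.2) with $\lambda>0$. Let $\Omega$ be a smooth open set compactly contained in a disc $B$. Let $m_\varepsilon$ be smooth maps into $\mathbb S^2$, equal to $-e_3$ outside $B$, with $1+m_{\varepsilon,3}\to2\cdot\mathbf 1_\Omega$ in $L^1$. Then*
$$\liminf_{\varepsilon\to0}E_\varepsilon(m_\varepsilon)\ge E_0(\Omega),$$
*and $E_\varepsilon(m_\varepsilon)\to E_0(\Omega)$ for some such family.*

**Remark.** For $h=0<\lambda$, the stationary circle of (1.3) has radius $R=(\beta/2\lambda)^{1/2}$. Thus $\kappa/2=2/\pi-\beta\varepsilon^2/(\pi R^2)$, in agreement with the coefficient $0.9605$ found in [11]. For $\lambda<0$, a circle held at radius $R$ by the field is linearly unstable to elliptic perturbations exactly when $|\lambda|R^2>5\beta/2$. This is how the elliptic instability of skyrmions appears in the limit flow.

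### 1.2. Outline of the Proof

We follow the scheme of de Mottoni and Schatzman [7] and Alikakos, Bates and Chen [1]. We construct an approximate solution $M$ and control the linearization there. For fields $\phi\perp M$, set
$$\langle\phi,\psi\rangle=\frac1\varepsilon\int\phi\cdot\psi\,dx,\qquad \|\phi\|_1^2=\|\phi\|^2+\|\varepsilon\nabla\phi\|^2,$$
$$A\phi=\phi+\gamma M\times\phi,\qquad D_t=P_M\partial_t,\qquad L\phi=P_M\,\mathcal G'(M)\phi .$$
The operator $L$ is symmetric, with
$$\langle L\phi,\phi\rangle=\frac1\varepsilon\int\Big(\varepsilon^2|\nabla\phi|^2-\phi_3^2+2\varepsilon\kappa\,\phi_\perp\cdot\nabla\phi_3-(M\cdot\mathcal H(M))|\phi|^2\Big)dx .\tag{1.6}$$

**Theorem 1.3.** *Let $M$ be given by Proposition 3.1. There is $C>0$ such that, for small $\varepsilon$, all $t\in[0,T]$ and all tangent fields $\phi\in H^2$,*
$$\langle L\phi,\phi\rangle\ge-C\varepsilon^4\|\phi\|^2 .\tag{1.7}$$
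*Moreover, there is a time-dependent quadratic form $\mathcal N$ with $C^{-1}\|\phi\|_1^2\le\mathcal N(\phi)\le C\|\phi\|_1^2$ such that every solution $\phi\in C^1_tH^2_x$ of*
$$\varepsilon^4AD_t\phi+L\phi=\Psi\tag{1.8}$$
*satisfies*
$$\varepsilon^4\frac{d}{dt}\mathcal N\le C\big(\varepsilon^4\mathcal N+\|\Psi\|\mathcal N^{1/2}+\|\Psi\|^2\big).\tag{1.9}$$

Spectrum inequalities for diffuse interfaces go back to [4, 7]. As in the fourth order inequality of [10], we split the quadratic form into kernel, cross and remainder terms, and control the amplitude of the kernel part in $H^2$.

Three points need care here.

- The form (1.6) is not given as a square. Lemma 2.2 finds a square structure at $\kappa=\kappa_0$.
- The slow modes must be accurate to high order. We obtain them by varying the curve, and keep only frequencies below $\eta/\varepsilon$. Related uses of tangent vectors and truncated slow spaces appear in [2, 5].
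- When $\gamma\ne0$, (1.7) does not directly give a stability estimate. We use an oblique splitting adapted to $A$.

Section 2 contains preliminaries, and Section 3 introduces the approximate solution and the slow modes. Sections 4–6 prove Theorem 1.3. Theorems 1.1 and 1.2 are proved in Sections 7 and 8. The asymptotic expansions are carried out in Appendix A.

## 2. Preliminaries

### 2.1. Geometry of the wall

We write the proof of Theorem 1.1 for a connected curve. For several components, each construction is made in each of the disjoint tubes.

Let $X(\sigma)$, $\sigma\in\mathbb T=\mathbb R/2\pi\mathbb Z$, parametrize the curve. Put $\ell=|X_\sigma|$ and $\partial_s=\ell^{-1}\partial_\sigma$. The outer normal $\nu$ satisfies $X_s=e_3\times\nu$ and $\nu_s=kX_s$. In the tube $|\varepsilon z|\le2\delta$ we use
$$x=X+\varepsilon z\nu,\qquad j=1+\varepsilon kz,\qquad K=\varepsilon k/j,\qquad \partial_*=\varepsilon j^{-1}\partial_s,\qquad dx=\varepsilon j\,dz\,ds .$$

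Let $\mathsf R$ be the rotation with columns $\nu,X_s,e_3$. To a function $u=(a,b)$ of $(z,\sigma)$ we attach the map
$$M[X,u]=\mathsf RU,\qquad U=(\cos b\sin\vartheta,\ \sin b,\ \cos b\cos\vartheta),\qquad \vartheta=\theta+a .$$
It is understood that $(\vartheta,b)$ is replaced by $\zeta(\varepsilon z)(\vartheta,b)+(1-\zeta(\varepsilon z))(\pi\mathbf 1_{z>0},0)$, and that the map is extended by $\pm e_3$. Thus $M[X,0]$ is the standard wall.

In the tube, we identify tangent fields with their components in the frame
$$E_1=\mathsf R(\cos\vartheta,0,-\sin\vartheta),\qquad E_2=M\times E_1 .$$
Then $A(a,b)=(a-\gamma b,\,b+\gamma a)$. We set $\mathbf w=(w,0)$. We have
$$\begin{gathered}\varepsilon^2\Delta M=\mathsf R\big(\partial_z^2+K\partial_z+(\partial_*+Ke_3\times)^2\big)U,\\ \varepsilon\nabla M_3=\mathsf R(\partial_zU_3,\partial_*U_3,0),\qquad \varepsilon\operatorname{div}M_\perp=\partial_zU_1+KU_1+\partial_*U_2 .\end{gathered}\tag{2.1}$$

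Suppose that the curve moves with normal velocity $V$. Let a dot denote the derivative at fixed $z$ in a parametrization that follows the normal trajectories. Then
$$\dot k=-V_{ss}-k^2V,\qquad \dot\ell=kV\ell .\tag{2.2}$$
At fixed $x$, for a scalar function $p$,
$$\begin{gathered}\partial_tp=\dot p-\varepsilon^{-1}Vp_z+zV_s\partial_*p,\qquad \partial_tM=\mathsf R(\partial_tU-j^{-1}V_s\,e_3\times U),\\ E_2\cdot\partial_tE_1=\sin b\,\partial_t\vartheta-j^{-1}V_s\cos b\cos\vartheta .\end{gathered}\tag{2.3}$$

### 2.2. The straight wall

Put $H=-\partial_z^2+1-2w^2$ and $L_0=\operatorname{diag}(H,H+\kappa_0w)$. Let $\mathcal S$ be the Schwartz class of $\mathbb R^2$-valued functions of $z$.

**Lemma 2.1.** *The operator $L_0$ is nonnegative, and $0$ is an isolated eigenvalue with eigenspace $\mathbb R\mathbf w$. If $r\in\mathcal S$ and $\int r\cdot\mathbf w=0$, then $L_0u=r$ has a unique solution $u=(a,b)\in\mathcal S$ with $a(0)=0$. Moreover,*
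$$\int w^2(f-\bar f)^2dz\le\int w^2f_z^2\,dz,\qquad \bar f=\frac12\int w^2f\,dz .\tag{2.4}$$

*Proof.* With $\mathsf B=\partial_z+\tanh z$, we have $H=\mathsf B^*\mathsf B$, $\mathsf B\mathsf B^*=1-\partial_z^2$ and $\mathsf B(wf)=wf_z$. Hence $H$ has spectrum $\{0\}\cup[1,\infty)$ and kernel $\mathbb Rw$, which gives (2.4). The operator $H+\kappa_0w$ has the same essential spectrum and no kernel.

An $L^2$ solution of $L_0u=r$ lies in every $H^n$. Therefore $(1-\partial_z^2)u\in\mathcal S$, and $u\in\mathcal S$. ∎

For the straight wall with $\kappa=\kappa_0$ and $h=0$, we have $M\cdot\mathcal H(M)=2w^2-1-\kappa_0w$. Write $\partial_y=\varepsilon\partial_s$. After one integration by parts, (1.6) becomes
$$\mathfrak q(a,b)=\iint\Big(a_z^2+a_y^2+b_z^2+b_y^2+(1-2w^2)(a^2+b^2)+\kappa_0w(b^2-2ba_y)\Big)dz\,ds .$$

**Lemma 2.2.** *The function $G$ is odd and $|G|\le w^2/2$. For compactly supported $f,g\in H^1(\mathbb R\times\mathbb T)$,*
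$$\mathfrak q(wf,wg)\ge\frac12\iint w^2\big(f_z^2+(f_y-g)^2+g_z^2+g_y^2\big)\,dz\,ds .\tag{2.5}$$

*Proof.* Since $\int w^2=2=\kappa_0\int w^3$, the function $G$ is odd. On $(-\infty,0)$, the derivative $G'=w^2(1-\kappa_0w)$ changes sign once, from positive to negative. So $G\ge0$ there. On the same interval,
$$(w^2/2-G)'=w^2(|\tanh z|+\kappa_0w-1)\ge0 .$$
This proves the bound on $G$.

Using $\kappa_0w^3=w^2-G'$, we find
$$\mathfrak q(wf,wg)=\iint w^2\big(f_z^2+(f_y-g)^2+g_z^2+g_y^2\big)-\iint G'(g^2-2gf_y).$$
Integrating by parts in $z$ and then in $y$ gives
$$-\iint G'(g^2-2gf_y)=2\iint G\big(f_zg_y-(f_y-g)g_z\big).$$
By the bound on $G$, this is at most half of the first integral in absolute value. ∎

### 2.3. Conventions

A *profile* is an $\varepsilon$-dependent smooth function $p(z,\sigma,t)$ on the tube such that every derivative of $p$, multiplied by any power of $z$, is bounded uniformly in $\varepsilon$. The letters $p,p_i$ denote profiles that may change from line to line. The cutoff $\zeta$ only produces terms of the form $\varepsilon^np$, with $n$ arbitrary, and we omit it from computations.

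In Sections 3–6, $\eta>0$ is small and $\varepsilon\le\eta^{10}$. The constants $c,C>0$ are independent of $\varepsilon$, $\eta$ and $t$ until $\eta$ is fixed at the end of Section 6.

## 3. Approximate solutions and slow modes

The next proposition is proved in Appendix A.

**Proposition 3.1.** *There are curves $\Gamma_\varepsilon(t)$ as in Theorem 1.1, with uniformly smooth constant speed parametrizations $X(\sigma,t)$ and normal velocity $V$, and a map*
$$M=M[X,u],\qquad u=\varepsilon u_1+\varepsilon^2u_2+\varepsilon^3\bar u,$$
*where $\bar u$ is a profile, such that the following hold.*

**(a)** *$\mathcal G(M)=\varepsilon^3VA\mathbf w+\varepsilon^4p$.*

**(b)** *$u_1$ is a fixed polynomial in $k$, and $u_2$ a fixed polynomial in $k,k_s$, with coefficients in $\mathcal S$. If $u_1,u_2$ are evaluated on an arbitrary curve and $\bar u$ is arbitrary, the expansion of $\mathcal G(M[X,u])$ starts at order $\varepsilon^3$. Its $\varepsilon^3$ coefficient contains $k_{ss}$ only through a term $F(z)k_{ss}$, where $F\in\mathcal S$ and $\int F\cdot\mathbf w\,dz=2\beta$.*

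**(c)** *There is $\widetilde M=M[X,u+v]$, where $v$ and its derivatives in $z,\sigma$ are $O(\varepsilon e^{-ct/\varepsilon^4})$, such that*
$$\|\widetilde M(0)-m_\varepsilon^{\Gamma(0)}\|_{H^3_\varepsilon}\le C\varepsilon^5 .$$
*The left side of (1.1) at $\widetilde M$ is bounded by $C\varepsilon^{10}(1+|z|)^{-1}$ in the tube and vanishes outside it.*

Fix $t$ and a smooth function $Z$ on $\mathbb T$. For small $\mu$, let $X^\mu=X-\mu\varepsilon Z\nu$. Define $u^\mu$ by evaluating $u_1,u_2$ on $X^\mu$, while keeping $\bar u$ fixed as a function of $(z,\sigma)$. The *slow mode* with amplitude $Z$ is
$$SZ=\partial_\mu M[X^\mu,u^\mu]\big|_{\mu=0},$$
where the derivative is taken at fixed $x$. For $Z$ independent of $t$, put $\dot SZ=D_t(SZ)$. These fields are supported in the tube.

**Lemma 3.2.** *With $\partial=\partial_\sigma$,*
$$SZ=Z\mathbf w+\varepsilon p_0Z+\sum_{i=1}^3\varepsilon^ip_i\partial^iZ,\tag{3.1}$$
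$$\dot SZ=-\varepsilon^{-1}VZ\mathbf w'+p_0Z+\sum_{i=1}^4\varepsilon^{i-1}p_i\partial^iZ,\tag{3.2}$$
$$LSZ=\varepsilon^3VZA\mathbf w'+\varepsilon^4F\partial_s^4Z+\varepsilon^4\sum_{i=0}^3p_i\partial^iZ+\varepsilon^5\big(p_4\partial^4Z+p_5\partial^5Z\big).\tag{3.3}$$

*Proof.* Apply (2.2) and (2.3) to the parameter $\mu$, with velocity $-\varepsilon Z$. The variation of $\partial_s^ik$ is $\varepsilon\partial_s^{i+2}Z$, plus $\varepsilon$ times lower derivatives of $Z$. Formula (3.1) follows.

The physical time derivative at fixed $x$ is $-\varepsilon^{-1}V\partial_z$ plus a vector field in $(\sigma,t)$ with bounded coefficients. Also $E_2\cdot\partial_tE_1=O(1)$, since $b=O(\varepsilon)$. So (3.2) follows from (3.1).

For (3.3), use $LSZ=P_M\partial_\mu\mathcal G(M[X^\mu,u^\mu])$. By (2.1), the components of $\mathcal G(M[X^\mu,u^\mu])$ depend on $X^\mu$ only through $\ell,\ell_\sigma,k,k_s,k_{ss},k_{sss}$. The last variable enters through $\partial_*^2(\varepsilon^2u_2)$, and so carries a factor $\varepsilon^4$. By (b) and Taylor's formula, these components equal
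$$\varepsilon^3\,\mathcal T(z,\sigma,t,\varepsilon;\ \ell,\ell_\sigma,k,k_s,k_{ss},\varepsilon k_{sss}).$$
Here $\mathcal T$ and its derivatives in the last six variables are profiles, and $\partial\mathcal T/\partial k_{ss}=F+\varepsilon p$.

Varying those six variables gives the second term of (3.3), and remainders of the stated form. By (2.3), working at fixed $x$ adds
$$\varepsilon^3Z\mathcal T_z-\varepsilon^4zZ_s\partial_*\mathcal T .$$
By (a), $\mathcal T=VA\mathbf w+\varepsilon p$ at $\mu=0$, which gives the first term of (3.3). Finally, the frame rotates at a rate that is $O(\varepsilon)$ times derivatives of $Z$ of order at most three. This contributes to the sum in (3.3). ∎

Let $|Z|_r$ be the $H^r(\mathbb T)$ norm. Let $\mathbb P$ be the space of real trigonometric polynomials of degree at most $\eta/\varepsilon$, and $\Pi$ the Fourier projection onto it. Then
$$\varepsilon|Z|_{r+1}\le2\eta|Z|_r\qquad(Z\in\mathbb P).\tag{3.4}$$
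From now on $S$ and $\dot S$ are restricted to $\mathbb P$. Their adjoints, for the $L^2(d\sigma)$ product, take values in $\mathbb P$.

By (4.2) below, $S^*AS$ has a bounded inverse for small $\eta$. Every tangent field therefore splits uniquely as
$$\phi=SZ+\psi,\qquad Z\in\mathbb P,\qquad S^*A\psi=0,\tag{3.5}$$
and $|Z|_0\le C\|\phi\|$.

## 4. Spectrum Condition: the kernel terms

**Proposition 4.1.** *For $Y,Z\in\mathbb P$,*
$$\|SY\|_1\le C|Y|_0,\qquad \|\dot SY\|\le C\varepsilon^{-1}|Y|_0,\qquad \|LSY\|\le C\eta^2\varepsilon^2|Y|_2,\tag{4.1}$$
$$|S^*ASZ-2\ell Z|_r\le C\eta|Z|_r\quad(r=0,1,2),\tag{4.2}$$
$$|\langle ASZ,\dot SY\rangle|\le C|Z|_1|Y|_1,\tag{4.3}$$
$$\Big|\varepsilon^{-4}\langle SZ,LSY\rangle-2\beta\int Z_{ss}Y_{ss}\,ds\Big|\le C\big(\eta|Y|_2+|Y|_1\big)|Z|_2 .\tag{4.4}$$

*Proof.* The bounds (4.1) follow from Lemma 3.2 and (3.4).

By (3.1) and $\int A\mathbf w\cdot\mathbf w=2$, integration by parts gives
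$$S^*AS=\Pi\Big(2\ell+\varepsilon c_0+\sum_{i=1}^6\varepsilon^ic_i\partial^i\Big),$$
with coefficients $c_i(\sigma,t)$ bounded in every $C^r$. Now (3.4) gives (4.2).

Write $jSZ=Z\mathbf w+r_Z$. By (3.1) and (3.4),
$$\|\partial^ir_Z\|_{L^2(dz\,d\sigma)}\le C\varepsilon|Z|_{i+1}\le C\eta|Z|_i\qquad(i=0,1,2).\tag{4.5}$$
We have $\int A\mathbf w\cdot\mathbf w'=\int\mathbf w\cdot A\mathbf w'=0$. Hence the first terms of (3.2) and (3.3) pair only with $r_Z$. This gains a factor $\varepsilon$, which proves (4.3). It also shows that the first term of (3.3) contributes $O(|Z|_1|Y|_0)$ to (4.4).

In the pairing with $F\partial_s^4Y$, integrate twice by parts. By Proposition 3.1(b) and (4.5), the result is $2\beta\int Z_{ss}Y_{ss}\,ds+O(\eta|Y|_2|Z|_2)$.

In the remaining terms, move up to two derivatives off $Y$. They are then bounded by $C(|Y|_1+\varepsilon|Y|_3)|Z|_2$, and (3.4) completes the proof. ∎

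## 5. Spectrum Condition: the remainder and cross terms

**Proposition 5.1.** *Let $\eta$ be small, let $\psi\in H^2$ satisfy $S^*A\psi=0$, and put $Q=\langle L\psi,\psi\rangle$. Then*
$$Q\ge c\eta^4\|\psi\|_1^2,\tag{5.1}$$
$$|\langle LSY,\psi\rangle|\le C\eta\,\varepsilon^2|Y|_2\,Q^{1/2}\qquad(Y\in\mathbb P).\tag{5.2}$$

*Proof.* **Localization.** Choose smooth functions of $\sqrt\varepsilon z$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $|z|\le\varepsilon^{-1/2}$ and $\chi_1=0$ for $|z|\ge2\varepsilon^{-1/2}$. Put $\psi^{\rm in}=\chi_1\psi$, $\psi^{\rm out}=\chi_2\psi$, and
$$\mathcal D^2=\mathfrak q(\psi^{\rm in})+\|\psi^{\rm out}\|_1^2 .$$
Splitting (1.6) with this partition costs $O(\varepsilon)\|\psi\|^2$.

On the support of $\chi_1$, we have $j=1+O(\sqrt\varepsilon)$, while $K$, $u$ and their derivatives are $O(\varepsilon)$. On the support of $\chi_2$, the map $M$ differs from $\pm e_3$ by $O(\varepsilon)$, together with its scaled derivatives. Therefore
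$$|Q-\mathcal D^2|\le C\sqrt\varepsilon\,\|\psi\|_1^2,\qquad \|\psi\|_1\le C(\mathcal D+\|\psi\|).\tag{5.3}$$

**High frequencies.** Write $\psi^{\rm in}=(wf,wg)$ on $\mathbb R\times\mathbb T$. By (2.4), (2.5) and Jensen's inequality,
$$\|\psi^{\rm in}-(w\bar f,w\bar g)\|_{L^2(dz\,d\sigma)}+|\bar f_y-\bar g|_0+|\bar g_y|_0\le C\mathcal D .\tag{5.4}$$
On the range of $1-\Pi$, the operator $\partial_y$ has an inverse of norm at most $C/\eta$. Hence
$$|(1-\Pi)\bar g|_0\le C\eta^{-1}\mathcal D,\qquad |(1-\Pi)\bar f|_0\le C\eta^{-2}\mathcal D .$$

**Low frequencies.** By (5.4) and (3.4), $|\Pi\bar g|_0\le C\mathcal D+C\eta|\Pi\bar f|_0$. By (3.1), the condition $S^*A\psi=0$ gives $|\Pi(\bar f-\gamma\bar g)|_0\le C\eta\|\psi\|$. For small $\eta$, it follows that
$$|\Pi\bar f|_0+|\Pi\bar g|_0\le C\mathcal D+C\eta\|\psi\| .$$
Adding the two frequency ranges gives $\|\psi\|\le C\eta^{-2}\mathcal D+C\eta\|\psi\|$. Absorbing the last term, we get
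$$\|\psi\|_1\le C\eta^{-2}\mathcal D,\qquad \|\Pi\psi^{\rm in}\|_{L^2(dz\,d\sigma)}\le C\eta^{-1}\mathcal D .\tag{5.5}$$
Since $\sqrt\varepsilon\,\eta^{-4}\le\eta$, (5.3) now gives $Q\ge\mathcal D^2/2$. This proves (5.1).

**The cross term.** The parametrization has constant speed, so $\partial_s^4Y\in\mathbb P$. Also $(j-\chi_1)F=O(\varepsilon)$ in $L^2(dz)$. Hence the second term of (3.3) contributes at most
$$C\varepsilon^4|Y|_4\big(\|\Pi\psi^{\rm in}\|_{L^2(dz\,d\sigma)}+\varepsilon\|\psi\|\big)\le C\eta\,\varepsilon^2|Y|_2\,\mathcal D .$$
The other terms contribute at most
$$C\big(\varepsilon^3|Y|_0+\varepsilon^4|Y|_3+\varepsilon^5|Y|_5\big)\|\psi\|\le C\eta^3\varepsilon^2|Y|_2\|\psi\| .$$
Together with (5.5), this proves (5.2). ∎

## 6. Proof of Theorem 1.3

Split $\phi$ as in (3.5). By (4.4), (5.2) and $|Z|_1^2\le|Z|_0|Z|_2$, we obtain for small $\eta$
$$\langle L\phi,\phi\rangle\ge c\varepsilon^4|Z|_2^2+\tfrac12Q-C\varepsilon^4|Z|_0^2 .$$
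This implies (1.7).

Now let $\phi$ solve (1.8), and put $Y=S^*A\phi=S^*ASZ$. By (4.2), $|Y|_r$ and $|Z|_r$ are comparable for $r\le2$. Note that $A$ commutes with $D_t$.

**The slow part.** Differentiating the definition of $Y$ gives
$$\frac{\varepsilon^4}2\frac d{dt}|Y|_0^2=-\langle SZ+\psi,LSY\rangle+\langle\Psi,SY\rangle+\varepsilon^4\langle ASZ+A\psi,\dot SY\rangle .$$
By (4.2)–(4.4) and interpolation, the two terms containing $SZ$ sum to at most $\varepsilon^4(-c|Y|_2^2+C|Y|_0^2)$. By (4.1), (5.1) and (5.2), the two terms containing $\psi$ are at most $C\eta\varepsilon^2|Y|_2Q^{1/2}$. Thus
$$\varepsilon^4\frac d{dt}|Y|_0^2+c\varepsilon^4|Y|_2^2\le C\varepsilon^4|Y|_0^2+C\eta^2Q+C\|\Psi\||Y|_0 .\tag{6.1}$$

**The fast part.** Equation (1.8) reads
$$\varepsilon^4D_t\psi+A^{-1}L\psi=\Xi-\varepsilon^4S\partial_tZ,\qquad \Xi=A^{-1}(\Psi-LSZ)-\varepsilon^4\dot SZ .\tag{6.2}$$
By (4.1), $\|\Xi\|\le\|\Psi\|+C\eta^2\varepsilon^2|Y|_2$. From Proposition 5.1, (3.4) and $Q\le\|L\psi\|\|\psi\|$ we get
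$$\|L\psi\|\ge c\eta^2Q^{1/2},\qquad |S^*L\psi|_0\le C\eta^3Q^{1/2}\le C\eta\|L\psi\| .\tag{6.3}$$

Differentiating the constraint in (3.5) gives $S^*AD_t\psi=-\dot S^*A\psi$. Applying $S^*A$ to (6.2) therefore yields
$$\varepsilon^4|\partial_tZ|_0\le C\big(\|\Xi\|+|S^*L\psi|_0+\varepsilon^3\|\psi\|\big)\le C\|\Xi\|+C\eta\|L\psi\| .$$

The time derivatives of $M$, $\varepsilon\nabla M$ and $\mathcal H(M)$ are $O(\varepsilon^{-1})$, and $\partial_t\psi=D_t\psi-(\psi\cdot\partial_tM)M$. So (1.6) gives
$$\frac{dQ}{dt}\le2\langle D_t\psi,L\psi\rangle+C\varepsilon^{-1}\|\psi\|_1^2 .$$
Insert (6.2) and use $\langle A^{-1}L\psi,L\psi\rangle=(1+\gamma^2)^{-1}\|L\psi\|^2$. For small $\eta$,
$$\varepsilon^4\frac{dQ}{dt}+c\|L\psi\|^2\le C\|\Xi\|^2+C\varepsilon^3\eta^{-4}Q .$$
By (6.3) and $\varepsilon\le\eta^{10}$, this gives
$$\varepsilon^4\frac{dQ}{dt}+c\eta^4Q\le C\eta^4\varepsilon^4|Y|_2^2+C\|\Psi\|^2 .\tag{6.4}$$

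**Conclusion.** Set $\mathcal N=|Y|_0^2+\eta^{-3}Q$. Adding $\eta^{-3}$ times (6.4) to (6.1), we obtain
$$\varepsilon^4\frac{d\mathcal N}{dt}+(c-C\eta)\big(\varepsilon^4|Y|_2^2+\eta Q\big)\le C\varepsilon^4|Y|_0^2+C\|\Psi\||Y|_0+C\eta^{-3}\|\Psi\|^2 .$$
Fix $\eta$ small. Then (1.9) follows. The equivalence of $\mathcal N$ and $\|\phi\|_1^2$ follows from (3.5), (4.1), (4.2) and (5.1). ∎

## 7. Proof of Theorem 1.1

We use stereographic coordinates centered at $M$:
$$m=\Sigma(\Phi)=\frac{(1-|\Phi|^2/4)M+\Phi}{1+|\Phi|^2/4},\qquad \Phi\perp M .$$
The map $\Sigma$ is conformal and preserves orientation, so $d\Sigma$ carries $M\times$ to $m\times$. Also $(d\Sigma)^{-1}=P_M+O(|\Phi|^2)$. Applying $(d\Sigma)^{-1}$ to the left side of (1.1) therefore gives
$$\varepsilon^4AD_t\Phi+L\Phi+\big(\varepsilon^4A\partial_tM+\mathcal G(M)\big)+\mathcal Q(x,t,\Phi,\varepsilon\nabla\Phi).\tag{7.1}$$
The function $\mathcal Q$ is smooth and vanishes to second order in its last two arguments. Its second derivatives in these arguments are bounded on bounded sets, uniformly in $\varepsilon$.

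In an orthonormal frame, (7.1) is a semilinear parabolic operator with principal part $\varepsilon^4(1+i\gamma)\partial_t-\varepsilon^2\Delta$. The equation thus has a unique local solution in every $H^r$, $r\ge3$. This solution continues as long as its $C^1$ norm stays bounded [21, Chapter 15].

Write $\widetilde M=\Sigma(\widetilde\Phi)$ and $\phi=\Phi-\widetilde\Phi$. By (1.4) and Proposition 3.1(c),
$$\|\phi(0)\|_{H^3_\varepsilon}\le C\varepsilon^5,\qquad \mathcal N(\phi(0))\le C\varepsilon^{11}.$$
Let $T_*\le T$ be the supremum of the times up to which the solution exists and satisfies
$$|\phi|+\varepsilon|\nabla\phi|\le\varepsilon^4 .\tag{7.2}$$
Subtract the expressions (7.1) for $\Phi$ and $\widetilde\Phi$. On $[0,T_*)$ we obtain (1.8), with
$$|\Psi|\le C\big(\varepsilon e^{-ct/\varepsilon^4}+\varepsilon^4\big)\big(|\phi|+\varepsilon|\nabla\phi|\big)+C\varepsilon^{10}(1+|z|)^{-1}\mathbf 1_{\rm tube}.$$
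Then (1.9) gives
$$\frac{d\mathcal N}{dt}\le C\big(1+\varepsilon^{-3}e^{-ct/\varepsilon^4}\big)\mathcal N+C\varepsilon^{12}.$$
The coefficient of $\mathcal N$ has a uniformly bounded time integral. By Grönwall's inequality, $\mathcal N\le C\varepsilon^{11}$. In particular $\|\phi(\varepsilon\,\cdot,t)\|_{L^2}\le C\varepsilon^5$.

Pass to the variables $x/\varepsilon$ and $\tau=t/\varepsilon^4$. Use the frame $E_1,E_2$ in the tube, and a constant frame where $M$ is constant. On each unit cylinder, $\phi$ solves a linear system with principal part $(1+i\gamma)\partial_\tau-\Delta$, uniformly bounded lower order coefficients, and source $O(\varepsilon^{10})$.

The local $W^{2,1}_5$ estimate, up to the initial time [13, Chapter VII], and Sobolev embedding give
$$|\phi|+\varepsilon|\nabla\phi|\le C\Big(\sup_{t<T_*}\|\phi(\varepsilon\,\cdot,t)\|_{L^2}+\|\phi(0)\|_{H^3_\varepsilon}+\varepsilon^{10}\Big)\le C\varepsilon^5 .$$
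For small $\varepsilon$ this improves (7.2). Hence the solution exists and satisfies (7.2) on all of $[0,T]$.

Since $u+v$ and its first derivatives in $z,\sigma$ are $O(\varepsilon)$, we obtain (1.5). The zeros of $m_3$ then lie within $C\varepsilon^2$ of $\Gamma_\varepsilon(t)$, where $\varepsilon\nabla m_3=-\nu+O(\varepsilon)$. The last assertion follows from the implicit function theorem. ∎

## 8. Proof of Theorem 1.2

The field term converges to $-2h|\Omega|$, so we may take $h=0$. Then
$$E_\varepsilon=(1-\lambda\varepsilon^2)W_\varepsilon+\lambda P_\varepsilon,\qquad P_\varepsilon=\int\Big(\frac\varepsilon2|\nabla m|^2+\frac{1-m_3^2}{2\varepsilon}\Big),$$
where $W_\varepsilon$ is the energy with $\kappa=\kappa_0$. As in [16], $P_\varepsilon\ge\int|\nabla m_3|$, so $\liminf P_\varepsilon\ge2|\Gamma|$.

**An identity.** We need a nonlinear version of Lemma 2.2. It is obtained by subtracting a divergence and a weighted topological density, a device used for skyrmions in [8].

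Where $|m_3|<1$, write
$$m=(w\,e,\,-\tanh(\xi/\varepsilon)),\qquad e=(\cos\varphi,\sin\varphi),\qquad \mathbf a=(\nabla\xi-e)/\varepsilon,$$
with $w$ and $G$ evaluated at $\xi/\varepsilon$. Elsewhere the energy density vanishes almost everywhere. The density of $\varepsilon^3W_\varepsilon$ is
$$\tfrac12\varepsilon^2w^2(|\mathbf a|^2+|\nabla\varphi|^2)+G'\,e\cdot\nabla\xi .$$
Since $\operatorname{div}e=e\wedge\nabla\varphi$,
$$G'\,e\cdot\nabla\xi=\varepsilon^2G\,\mathbf a\wedge\nabla\varphi+\varepsilon\operatorname{div}(Ge)-\varepsilon G\,\nabla\xi\wedge\nabla\varphi .$$

The field $Ge$ is a Lipschitz function of $m$ that vanishes at the poles, so its divergence integrates to zero. The last term is a constant times the pullback of $(G/w^2)\,dA_{\mathbb S^2}$. This form has a bounded density that is odd in $m_3$. By the degree formula, the last term also integrates to zero. Thus
$$W_\varepsilon=\frac1{2\varepsilon}\int\Big(w^2(|\mathbf a|^2+|\nabla\varphi|^2)+2G\,\mathbf a\wedge\nabla\varphi\Big)dx .\tag{8.1}$$

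Put $\varrho=\frac12(w^2-G^2/w^2)$, so that $\int\varrho\,dz=\beta$. Using $|G|\le w^2/2$, or minimizing over $\mathbf a$, we get respectively
$$W_\varepsilon\ge\frac1{4\varepsilon}\int w^2|\mathbf a|^2dx,\qquad W_\varepsilon\ge\frac1\varepsilon\int\varrho\,|\nabla\varphi|^2dx .\tag{8.2}$$

**Lower bound.** We may work along a sequence with bounded energies. For almost every $z$, each level set $\{\xi=\varepsilon z\}$ is a finite union of regular loops. Parametrize them by
$$dx/d\tau=\nabla^\perp\xi=e^\perp+\varepsilon\mathbf a^\perp .$$
Summing over the loops, put
$$I_\varepsilon(z)=\int|\nabla\varphi|^2d\tau,\qquad J_\varepsilon(z)=\int(1+|\mathbf a|^2)\,d\tau .$$
The coarea formula and (8.2) give $\int\varrho I_\varepsilon\,dz\le W_\varepsilon$ and $\int\varrho J_\varepsilon\,dz\le C$.

We claim that $\liminf I_\varepsilon(z)\ge\int_\Gamma k^2$ along any subsequence on which $I_\varepsilon(z)+J_\varepsilon(z)$ is bounded.

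Indeed, $d\varphi/d\tau=e^\perp\cdot\nabla\varphi$ up to an error $O(\varepsilon)$ in $L^1$. So there is $\tau_0>0$ such that $\varphi$ oscillates by at most $1$ on every loop of period below $\tau_0$. Since such a loop closes, its period is at most $2\varepsilon\int|\mathbf a|\,d\tau$. These short loops have total length $O(\varepsilon)$.

The other loops are bounded in number. Along a subsequence they converge uniformly, together with $\varphi$, to closed unit speed $H^2$ curves with tangent $e^\perp$. By lower semicontinuity, the total squared curvature of these curves is at most $\liminf I_\varepsilon(z)$.

The sets $\{m_3>-\tanh z\}$ converge to $\Omega$ in $L^1$. By lower semicontinuity of the perimeter, the limit curves cover $\Gamma$. At almost every $\tau$ with $x(\tau)\in\Gamma$, the first two derivatives of $d(x(\tau))$ vanish. There the curvature of the limit curve is $\pm k$. This proves the claim.

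Consequently $\liminf(I_\varepsilon+\mu J_\varepsilon)\ge\int_\Gamma k^2$ for almost every $z$ and every $\mu>0$. Apply Fatou's lemma and let $\mu\to0$. We obtain $\liminf W_\varepsilon\ge\beta\int_\Gamma k^2$.

**Upper bound.** Let $\omega(z)=-\int_0^zG/w^2$. In the standard wall, with $\delta$ small, replace $\theta(z)$ by $\theta(z+\varepsilon k\omega(z))$. Away from the cutoff,
$$\mathbf a=-kGw^{-2}\nu+O(\varepsilon|z|),\qquad \nabla\varphi=kX_s/j .$$
The cutoff region contributes an exponentially small amount. By (8.1), $W_\varepsilon\to\beta\int_\Gamma k^2$. Also $P_\varepsilon\to2|\Gamma|$. ∎

## Appendix A. Asymptotic expansions

We prove Proposition 3.1. We first seek formal series
$$u=\sum_{n\ge1}\varepsilon^nu_n,\qquad V=\sum_{n\ge0}\varepsilon^nV_n,$$
where $u_n=(a_n,b_n)$ and $V_n$ are polynomials in $k,k_s,k_{ss},\dots$. Their coefficients lie in $\mathcal S$ and $\mathbb R$ respectively. Time derivatives of these polynomials are computed from (2.2).

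Insert $M[X,u]$ into (1.1), using (2.1) and (2.3). The constants $\pm e_3$ are exact solutions, so all coefficients of the resulting series are Schwartz functions of $z$. The term of order zero vanishes. The coefficient of $\varepsilon^n$ is
$$L_0u_n-V_{n-3}A\mathbf w+\mathcal R_n,\tag{A.1}$$
where $V_i=0$ for $i<0$. The term $\mathcal R_n$ involves only $u_i$ with $i<n$ and $V_i$ with $i<n-3$.

### A.1. The first three orders

If $a=O(\varepsilon)$ and $b=O(\varepsilon^2)$, then (2.1) gives the following components of $\mathcal G$:
$$\begin{aligned}\mathcal G_1&=\mathcal B-\partial_*^2\vartheta+\kappa_0w\,\partial_*b+\varepsilon^3hw+O(\varepsilon^4),\\ \mathcal G_2&=(H+\kappa_0w)b-w\,\partial_*K-\kappa_0w\,\partial_*\vartheta+O(\varepsilon^3),\end{aligned}\tag{A.2}$$
where
$$\mathcal B=-\vartheta_{zz}-K\vartheta_z+(1+K^2)\sin\vartheta\cos\vartheta+\kappa K\sin^2\vartheta .$$
Multiply $\mathcal B$ by $j\vartheta_z$ and integrate by parts, using $\pi\kappa/2-2=-2\lambda\varepsilon^2$. This gives the identity of formal series
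$$\int j\mathcal B\vartheta_z\,dz=\varepsilon k\Big(-2\lambda\varepsilon^2+\frac12\int\big(K^2\sin^2\vartheta-(\vartheta_z-\sin\vartheta)^2\big)dz\Big).\tag{A.3}$$
This is the Pohozaev computation used for radial skyrmions in [11]. The right side is $O(\varepsilon^3)$.

At order $\varepsilon$ we need $Ha_1=k(w-\kappa_0w^2)$. With $\omega(z)=-\int_0^zG/w^2$, we have $H(w\omega)=G'/w$. So we take
$$u_1=(kw\omega,\,0).$$

At order $\varepsilon^2$, (A.3) shows that the first component is orthogonal to $w$. Lemma 2.1 then gives $a_2$, which is $k^2$ times a Schwartz function. The second component requires
$$(H+\kappa_0w)b_2=k_s(w+\kappa_0w^2\omega),$$
whose solution is $b_2=k_sw(\omega+1)$.

Now $\mathcal B=\varepsilon^3\mathcal B_3+O(\varepsilon^4)$ and $\vartheta_z-\sin\vartheta=-\varepsilon kG/w+O(\varepsilon^2)$. By (A.3),
$$\int\mathcal B_3w\,dz=\beta k^3-2\lambda k .$$
The terms $-\partial_*^2\vartheta+\kappa_0w\partial_*b$ in (A.2) contribute $\varepsilon^3k_{ss}F_1$, where $F_1=-w\omega+\kappa_0w^2(\omega+1)$. Moreover,
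$$\int F_1w\,dz=2-\int G'\omega\,dz=2-\int G^2/w^2\,dz=2\beta .$$
This proves (b), with $F=(F_1,0)$.

The solvability condition for (A.1) at $n=3$ is therefore
$$2V_0=2\beta k_{ss}+\beta k^3-2\lambda k+2h,$$
which is (1.3).

### A.2. Higher orders

For each $n\ge3$, set $V_{n-3}=\frac12\int\mathcal R_n\cdot\mathbf w\,dz$. Then choose $u_n$ by Lemma 2.1 so that (A.1) vanishes.

Next, solve $V=\sum\varepsilon^nV_n$ formally by a normal graph over $\Gamma(t)$, of height $\sum_{n\ge1}\varepsilon^n\rho_n$. The equation of order zero is (1.3). At order $n\ge1$ we obtain a linear equation
$$\partial_t\rho_n+\beta\partial_s^4\rho_n+(\text{lower order terms in }\rho_n)=(\text{terms in }\rho_1,\dots,\rho_{n-1})$$
with smooth coefficients. It has a smooth solution on $[0,T]$ for any smooth initial value. We take $\rho_1(0)=0$ and choose the other initial values below.

### A.3. The initial layer

Let $\tau=t/\varepsilon^4$. Call a function of $(z,\sigma,\tau)$ *decaying* if, for some $c>0$, all its derivatives multiplied by powers of $z$ are $O(e^{-c\tau})$.

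**Lemma A.1.** *Let $r$ be decaying, and let $v^0\in\mathcal S$ depend smoothly on $\sigma$. There is a smooth function $\rho(\sigma)$ such that the solution of*
$$A\partial_\tau v+L_0v=r,\qquad v(0)=v^0+\rho\,\mathbf w,$$
*is decaying.*

*Proof.* The quantity $I=\int Av\cdot\mathbf w\,dz$ satisfies $\partial_\tau I=\int r\cdot\mathbf w\,dz$. Choose $\rho$ so that $I\to0$ as $\tau\to\infty$. After subtracting the decaying function $I\mathbf w/2$, we may assume that $I\equiv0$.

On this complement of the kernel, $q=\int L_0v\cdot v\,dz$ is comparable to $\|v\|_{H^1}^2$, and $q\le C\|L_0v\|_{L^2}^2$. Since
$$\partial_\tau q\le-c\|L_0v\|_{L^2}^2+C\|r\|_{L^2}^2,$$
$v$ decays exponentially in $H^1$.

The operator $L_0$ differs from $1-\partial_z^2$ by a Schwartz potential. Repeated use of Duhamel's formula for $A\partial_\tau+1-\partial_z^2$ gives decay in all polynomially weighted Sobolev norms. Derivatives in $\sigma$ solve equations of the same type, and derivatives in $\tau$ are read from the equation. ∎

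Add $v=\sum_{n\ge1}\varepsilon^nv_n(z,\sigma,\tau)$ to $u$, and expand the slow quantities at $t=\varepsilon^4\tau$. The coefficient of $\varepsilon^n$ in the additional residual is
$$A\partial_\tau v_n+L_0v_n-r_n .$$
Every term of $r_n$ contains some $v_i$ with $i<n$, or one of its derivatives. Hence $r_n$ is decaying. It involves no $\rho_i$ with $i>n$.

In the coordinates of the perturbed initial curve, the signed distance to $\Gamma(0)$ equals $\varepsilon z+\varepsilon^2\rho_2(0)+\cdots$. The standard wall $m_\varepsilon^{\Gamma(0)}$ therefore has the form $M[X,u^{\rm in}]$, up to terms smaller than any power of $\varepsilon$, with
$$u_n^{\rm in}=\rho_{n+1}(0)\,\mathbf w+(\text{Schwartz terms determined by }\rho_2(0),\dots,\rho_n(0)).$$
We require $v_n(0)=u^{\rm in}_n-u(0)_n$, where $u(0)_n$ is the coefficient of $\varepsilon^n$ in $u$ at $t=0$. Lemma A.1 then determines $\rho_{n+1}(0)$ and a decaying $v_n$, by induction on $n$.

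Finally, truncate $u$ and $v$ after order $9$, and the height after order $10$. Reparametrize the curves by constant speed.

Taylor's formula bounds the residual of $\widetilde M$ by $C\varepsilon^{10}(1+|z|)^{-1}$, since powers of $z$ and $\tau$ are absorbed by the decay. It also shows that the initial error has the form $\varepsilon^{10}p$. This proves (c).

In the same way, the residual of $M$ has the form $\varepsilon^{10}p$. By (2.3), $\varepsilon^4\partial_tM=-\varepsilon^3V\mathbf w+\varepsilon^4p$, and (a) follows. ∎
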